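\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cJ}{\mathcal J}
\newcommand{\dd}{\mathsf d}
\newcommand{\bb}{\mathsf b}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\dist}{dist}

\title[Fick's law with unknown invariant measures]{Hydrodynamic limit and Fick's law for exclusion processes with unknown invariant measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the diffusive hydrodynamic limit, for the density and the current, of exclusion processes on $\Z^d$, $d\ge2$, that need not be reversible or gradient and whose invariant measures are not known. The result covers every finite range, reflection symmetric, attractive dynamics with rates close to those of a symmetric exclusion process. In particular it covers an arbitrary finite range, reflection symmetric exclusion dynamics superposed with stirring of suitable range at a large but fixed rate. The diffusion matrix depends on the density and is in general not symmetric. We also obtain Fick's law with a power rate, uniformly in the initial configuration, and we classify the invariant measures.
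\end{abstract}

\maketitle

\section{Introduction}

The macroscopic theory of a diffusive lattice gas consists of the conservation law and Fick's law,
\begin{equation}\label{fick}
\partial_t\rho+\nabla\cdot J(\rho)=0,\qquad J(\rho)=-\cD(\rho)\nabla\rho .
\end{equation}
These equations are expected to hold for any well mixing local dynamics that conserves particles and has no preferred direction \cite{Spohn}. Their derivations assume much more. The entropy methods \cite{GPV,Yau} and the non-gradient method \cite{V,VY,KL} start from an explicit family of invariant product or Gibbs measures. So do the non-reversible \cite{Ko} and quantitative \cite{FGW} extensions of the latter. Without detailed balance such measures are exceptional. Generically one expects stationary correlations with power law decay \cite{GLMS}; see \cite{DHP} for chiral models.

De Carlo, Gabrielli and Gon\c calves \cite{DGG} derived \eqref{fick} with a non-symmetric matrix $\cD$ for an exclusion process with vorticity. Their rates are tuned so that Bernoulli measures are invariant and a generalized gradient condition holds, and they observe that small changes of the rates destroy this structure. The natural question is whether \eqref{fick} survives such changes.

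We prove \eqref{fick} with no algebraic identity imposed on the rates other than symmetry under translations and under $x\mapsto-x$. We assume that the process is attractive and that its rates are within $\epsilon_0$ of those of a symmetric exclusion process. The number $\epsilon_0$ does not depend on the scaling parameter. Hence, unlike in limits with diverging stirring rate \cite{DFL}, the perturbation changes both the local equilibria and $\cD$. Attractiveness is automatic when the symmetric jumps cover the range of the perturbation, so the result then holds for all small perturbations of that range.

A simple example in $d=2$ is the following. A particle jumps to an empty neighbouring site at rate $1+\epsilon$ if there is a particle on its left, relative to the direction of the jump, and at rate $1$ otherwise. This model is not gradient and does not preserve Bernoulli measures. We obtain \eqref{fick} with
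\begin{equation}\label{chiral}
\cD(\rho)=\big(1+\epsilon\rho(2-\rho)\big)\,\mathbb I+2\epsilon\rho(1-\rho)\begin{pmatrix}0&-1\\1&0\end{pmatrix}+o(\epsilon).
\end{equation}

To our knowledge, no diffusive limit was known for non-gradient exclusion processes with unknown invariant measures. For attractive systems with non-explicit invariant measures, the Euler limit in one dimension is proved in \cite{BGRS}, and the translation invariant stationary measures are studied in \cite{GS}. The closest diffusive result is that of Bricmont and Kupiainen \cite{BK}. They use a renormalization group to prove diffusion of a small amount of energy driven by a rapidly mixing environment. Here the environment is the conserved field itself, and the limit equation is nonlinear. We do not treat $d=1$, large perturbations, or non-attractive rates.

The proof is a bootstrap on the mean velocity $b_t$ of a second class particle. Suppose that $b_t$ is at most a small multiple of $t^{-3/5}$ up to time $T$, for all initial configurations. Then second class particles are almost Brownian. It follows that an observable evolved for a time $L^2$ is smooth, to a high order, under changes of the density smaller than $1/L$. By interpolation, as in Nash--Moser schemes \cite{Mo}, a bound on its size then bounds its derivatives, and we can expand it in the slowly varying density field. Modulo gradients, an odd observable has neither a linear nor a quadratic part. The current modulo gradients therefore decays fast, and this gives $|b_T|\le T^{-5/8}$, which closes the bootstrap.

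Section \ref{models} defines the models and Section \ref{results} states the theorems. Section \ref{second} contains the estimates on second class particles, Section \ref{flat} the interpolation, and Section \ref{RG} the renormalization. The theorems are proved in Section \ref{proofs}.

\subsection{Notation}
For $\eta\in\{0,1\}^{\Z^d}$, let $\eta^{x,y}$ be obtained by exchanging the values at $x$ and $y$. Set $\tau_x\eta=\eta(\cdot-x)$, $\tau_xF(\eta)=F(\tau_{-x}\eta)$ and $\check\eta(x)=\eta(-x)$. A function $F$ is \emph{odd} if $F(\check\eta)=-F(\eta)$. We write
\[
\nabla_{x,y}F(\eta)=F(\eta^{x,y})-F(\eta),\qquad \dd_xF=F|_{\eta(x)=1}-F|_{\eta(x)=0},\qquad \dd_A=\prod_{x\in A}\dd_x .
\]
The supremum norm is $\|\cdot\|$. Functions of $\eta$ are continuous and satisfy $\sum_x\|\dd_xF\|<\infty$. We put $\phi\cdot\eta=\sum_x\phi(x)\eta(x)$. The product measure with constant or variable density $\varrho$ is $\nu_\varrho$. The average over a lattice cube $Q$ is $\Av_Q$. For a function $u$ on $\Z^d$, $\nabla u$ is the vector of forward differences. Finally $\bar t=1+t$.

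\section{The models}\label{models}

\subsection{The jump rates}
Fix $d\ge2$, $R\ge1$ and an even function $p\ge0$ supported in $\{0<|y|\le R\}$ and positive on the unit vectors. We consider the generator
\[
\cL F=\sum_{x,y}c_{x,y}\nabla_{x,y}F,\qquad c_{x,y}(\eta)=\eta(x)(1-\eta(y))\,\hat c_{x,y}(\eta),\quad \hat c_{x,y}\ge0,
\]
with semigroup $P_t$ (see \cite{Li}), under three assumptions.
\begin{itemize}
\item[(A1)] $\hat c_{x,y}$ vanishes for $|x-y|>R$ and depends only on sites within distance $R$ of $x$. Moreover $\hat c_{x+z,y+z}=\tau_z\hat c_{x,y}$ and $\hat c_{-x,-y}(\check\eta)=\hat c_{x,y}(\eta)$.
\item[(A2)] If $\eta(z)=0$ and $\xi=\eta+\delta_z$, then
\begin{align*}
\sum_{x\ne z}\big(c_{x,y}(\eta)-c_{x,y}(\xi)\big)_+&\le c_{z,y}(\xi)\quad\text{whenever }\xi(y)=0,\\
\sum_{y\ne z}\big(c_{x,y}(\xi)-c_{x,y}(\eta)\big)_+&\le c_{x,z}(\eta)\quad\text{whenever }\eta(x)=1.
\end{align*}
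\item[(A3)] $\|\hat c_{x,y}-p(y-x)\|\le\epsilon$.
\end{itemize}
Condition (A2) is the attractiveness criterion of Gobron and Saada \cite{GS}, written for one discrepancy. The instantaneous current at the origin is the odd vector function
\begin{equation}\label{j}
j=\frac12\sum_y y\,(c_{0,y}-c_{y,0})=k_p\cdot\eta+w,\qquad k_p(y)=-\frac12\,y\,p(y),\quad \|w\|\le C\epsilon .
\end{equation}
For a kernel $k:\Z^d\to\R^d$ we set $\cD[k]=-\sum_yk(y)\otimes y$. The matrix $D_p=\cD[k_p]$ is symmetric and positive definite.

\subsection{Examples}
Suppose that $\hat c_{x,y}$ depends only on sites $z$ with $p(z-x)p(z-y)>0$. Then (A2) follows from (A3) for small $\epsilon$. Indeed its left-hand sides are $O(\epsilon)$, and they vanish unless the right-hand sides are of order one. This gives two families.

First, take \emph{any} rates satisfying (A1) with range $R_0$, and add stirring at rates $\epsilon^{-1}p$, where $p(y)>0$ for $0<|y|\le2R_0$. After a change of the time unit, our results apply for every small fixed $\epsilon$. Second, take the model of \cite{DGG} with small vorticity and add symmetric exclusion along the diagonals of the faces. Our results apply to every small modification obeying (A1) in which the rate of a jump depends on the faces that contain it.

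The example \eqref{chiral} has $\hat c_{x,x+e}=1+\epsilon\,\eta(x+e^\perp)$ for unit vectors $e$, where $e^\perp$ is $e$ rotated by $\pi/2$. Here (A2) holds for $0\le\epsilon\le1$. The total current $\sum_x\tau_xj$ of the configuration $\{0,e_1,e_2\}$ is $-\epsilon e_1$, so no generalized gradient condition holds. Also $\nu_\rho(\cL[\eta(0)\eta(e_1)])=-2\epsilon\rho^2(1-\rho)^2$, so $\nu_\rho$ is not invariant for $0<\rho<1$.

\subsection{Second class particles}
Couple $\eta$ and $\xi=\eta+\delta_z$ as in \cite{GS}. For $x,y\ne z$, both make the jump $x\to y$ at the smaller of the two rates. An excess jump $x\to y$ of $\eta$ is paired with the jump $z\to y$ of $\xi$. An excess jump $x\to y$ of $\xi$ is paired with the jump $x\to z$ of $\eta$. This is possible by (A2). The remaining jumps from or to $z$ are made alone. The two configurations always differ at a single site $X_t$, the \emph{second class particle}. Hence
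\begin{equation}\label{rep}
\dd_xP_tF(\eta)=\E\big[\dd_{X_t}F(\eta_t)\big],\qquad X_0=x.
\end{equation}
Define $\bb F=\sum_x\dd_0\tau_xF$. Then $\bb\tau_xF=\bb F$, and \eqref{rep} gives
\begin{equation}\label{bcomm}
\bb P_tF(\eta)=\E\big[(\bb F)(\tau_{-X_t}\eta_t)\big],\qquad X_0=0 .
\end{equation}
A jump of $X$ is the displacement in $\xi$ minus the displacement in $\eta$. So the drift of $X$ is $(\bb j)(\tau_{-X_t}\eta_t)$, and its mean velocity is
\[
b_t=\bb P_tj=\bb P_tw .
\]
By \eqref{bcomm}, $\|b_t\|$ is nonincreasing and at most $C\epsilon$.

A \emph{chain} is a sequence $\xi^0,\dots,\xi^m$ in which consecutive terms differ at one site. Let $\xi^0$ evolve with generator $\cL$. Recursively, let $\xi^i$ answer the jumps of $\xi^{i-1}$ with the conditional probabilities of the coupling, and make its unpaired jumps at the prescribed rates. This is a Markov process in which each consecutive pair is the coupling above, and each consecutive subchain evolves as a chain.

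An increasing chain is described by a state $z$ that gives each site a class: particle, hole, or one of the \emph{tags} $1,\dots,m$. The tags have positions $\mathbf X=(X^1,\dots,X^m)$. We denote the semigroup and generator by $\mathbf P_t$ and $\mathbf L$. Two tags \emph{collide} when they are within distance $4R$, and \emph{clusters} are the connected components for this relation. The construction gives the following facts.
\begin{itemize}
\item[(P1)] $\mathbf L$ is the sum of the stirring of classes at rates $(1-C_m\epsilon)p$ and of local transitions with total rate at most $C_m'\epsilon$ per site.
\item[(P2)] A transition that is not a common jump of all the $\xi^i$ takes place within distance $2R$ of a single cluster. Until the first collision the order of the tags is irrelevant. Until that time, declaring some tags to be particles or holes produces the chain with the remaining tags.
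\end{itemize}

\section{Scaling limits}\label{results}

The theorems below hold under (A1)--(A3) with $\epsilon\le\epsilon_0$, where $\epsilon_0>0$ depends only on $d$, $R$ and $p$.

\subsection{Empirical measure and current}
Let $\mathcal N_{x,y}(t)$ count the jumps from $x$ to $y$ up to time $t$. For a function $f$ and a vector field $G$ on $\R^d$, both smooth with compact support, define
\[
\pi^N_t(f)=N^{-d}\sum_xf(x/N)\,\eta_{tN^2}(x),\qquad
\cJ^N_t(G)=N^{-d}\sum_{x,y}\mathcal N_{x,y}(tN^2)\int_{x/N}^{y/N}G\cdot dl ,
\]
the integral being along the segment. Then $\pi^N_t(f)=\pi^N_0(f)+\cJ^N_t(\nabla f)$.

\subsection{Typical current}
The linear response of the current at time $t$ to an initial density gradient is
\[
\cD_t(\rho)=\Gamma_\rho(P_tj),\qquad\text{where}\quad \Gamma_\rho(F)=-\sum_x\nu_\rho(\dd_xF)\otimes x .
\]
For a given initial configuration $\eta$ we write $u(t,x)=\E_\eta[\eta_t(x)]$. Let $a=1/(100d)$.

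\begin{theorem}\label{thF}
The limit $\cD(\rho)=\lim_{t\to\infty}\cD_t(\rho)$ exists uniformly on $[0,1]$. It is H\"older continuous and its symmetric part is positive definite. For every initial configuration, every $t\ge1$ and every cube $Q$ of side $\lceil t^{1/4}\rceil$,
\begin{equation}\label{microfick}
\Big|\Av_{x\in Q}\Big(\E_\eta[\tau_xj(\eta_t)]+\cD(u(t,x))\nabla u(t,x)\Big)\Big|\le C\,t^{-1/2-a}.
\end{equation}
Moreover $\cD(\rho)=\Gamma_\rho(j)+o(\epsilon)$ as $\epsilon\to0$, uniformly in $\rho$ and in the rates.
\end{theorem}

Formula \eqref{chiral} is obtained by computing $\Gamma_\rho(j)$.

\subsection{Hydrodynamics}
Let $H(\rho)=\int_0^\rho\cD$. A weak solution of \eqref{fick} is a measurable function $\rho$ with values in $[0,1]$ such that, for all $t$ and $f$,
\[
\int\rho_tf-\int\rho_0f=\int_0^t\!\!\int\sum_{i,l}H_{il}(\rho_s)\,\partial_i\partial_lf .
\]

\begin{theorem}\label{thH}
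Let $\rho_0:\R^d\to[0,1]$ be measurable. Equation \eqref{fick} has a unique weak solution $\rho$ with initial datum $\rho_0$. Suppose that $\pi_0^N(f)\to\int\rho_0f$ in probability for every $f$. Then for all $t$, $f$ and $G$, in probability,
\[
\pi^N_t(f)\to\int\rho_tf,\qquad \cJ^N_t(G)\to\int_0^t\!\!\int\sum_{i,l}H_{il}(\rho_s)\,\partial_lG_i .
\]
\end{theorem}

The second limit is the weak form of $J=-\cD(\rho)\nabla\rho$, antisymmetric part included.

\begin{theorem}\label{thE}
For every $\rho\in[0,1]$, $\nu_\rho P_t$ converges to an invariant measure $\mu_\rho$, which is translation invariant and has density $\rho$. For every local $F$, all $\eta$, $x$ and $t\ge1$,
\[
\big|\E_\eta[\tau_xF(\eta_t)]-\mu_{u(t,x)}(F)\big|\le C_F\,t^{-1/5}.
\]
Every invariant measure is a mixture of the $\mu_\rho$.
\end{theorem}

\section{Estimates on second class particles}\label{second}

In Sections \ref{second}--\ref{RG} we assume, for some $T\ge1$ and a small $\epsilon_1\ge\epsilon$, that
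\begin{equation}\label{H}
\|b_t\|\le\epsilon_1\bar t^{\,-3/5}\qquad\text{for }t\le T. \tag{$\mathrm H_T$}
\end{equation}
Times are at most $T$, or a fixed multiple of $T$, to which the bounds extend by the Markov property. Constants never depend on $T$, on the initial state, or on the particular rates. Proposition \ref{close} will show that \eqref{H} holds for all $T$.

\subsection{Brownian approximation}

\begin{lemma}\label{BM}
(a) Given $h$, if $\epsilon_1$ is small then $\E\exp\big(h\,\bar t^{\,-1/2}\sup_{s\le t}|X_s-X_0|\big)\le C$.

(b) Fix $m$. Along any sequence of rates, initial states and scales with $\epsilon_1\to0$, $t\to\infty$ and $t=O(T)$, the process $s\mapsto t^{-1/2}(\mathbf X_{ts}-\mathbf X_0)$ converges in law to $m$ independent Brownian motions with covariance $2D_p$.

(c) Fix also $\theta,\Lambda>0$. If in (b) the tags start at mutual distances at least $\theta\sqrt t$, the probability of a collision before time $\Lambda t$ tends to zero.
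\end{lemma}

\begin{proof}
Write $X_t-X_0=M_t+I_t$, where $I_t$ is the integrated drift. The martingale $M$ has bounded jumps and rates, so it satisfies the bound in (a). For $I$ we use a dyadic argument in the spirit of \cite{MW}. Let $n(t)$ be the supremum of $\|I_t\|_{L^2}$ over initial states. By \eqref{H}, $n(t)\le\epsilon_1t$ and $|\E I_t|\le3\epsilon_1\bar t^{\,2/5}$. The Markov property gives
\[
n(2t)^2\le2n(t)^2+6\epsilon_1\bar t^{\,2/5}n(t),\qquad\text{so}\qquad n(2t)\le\sqrt2\,n(t)+3\epsilon_1\bar t^{\,2/5}.
\]
Hence $n(t)\le C\epsilon_1\sqrt t$. Ottaviani's inequality and the strong Markov property then give
\[
\Prob\Big(\sup_{s\le t}|I_s|\ge iC\epsilon_1\sqrt t\Big)\le2^{-i},\qquad i\ge1 .
\]
This proves (a) and shows that $I$ disappears in the limit (b).

Each $M^i$ has bracket $2D_pt+O(\epsilon t)$, and two tags jump together only while some pair is colliding. Under pure stirring the difference of two tags is an irreducible symmetric walk on $\Z^d\setminus\{0\}$. So the expected time spent in collision before time $t_0$ is $o(t_0)$, uniformly in the starting point. By (P1) it is $o(t_0)+O(\epsilon t_0^2)$ for the chain. The rescaled cross brackets therefore vanish, and the martingale central limit theorem gives (b).

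For (c), consider two tags and measure their distance in a norm that makes the limit isotropic. Since $d\ge2$, a Brownian distance doubles before it halves with probability at least $1/2$. By (b), given $\theta'>0$ there is $i_0$ such that, for small $\epsilon_1$, the distance goes from level $2^i$ to $2^{i+1}$ before $2^{i-1}$ with probability at least $1/2-\theta'$. This holds for all $i\ge i_0$ with $4^i=O(T)$. Before a collision the distance must visit a level $2^J$ comparable to $\theta\sqrt t$. Fix $n$. By the gambler's ruin formula, the probability of going from there to $2^{i_0}$ before $2^{J+n}$ vanishes as $t\to\infty$ and then $\theta'\to0$. By (a), the probability of reaching $2^{J+n}$ within time $\Lambda t$ is small when $n$ is large.
\end{proof}

\begin{lemma}\label{heat}
Given $m$ and $\delta>0$, if $\epsilon_1$ is small then
\[
\Prob(\mathbf X_t=\mathbf y)\le C\,\bar t^{\,-dm/2+\delta}\exp\big(-|\mathbf X_0-\mathbf y|/\sqrt{\bar t}\,\big).
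\]
\end{lemma}

\begin{proof}
Let $\phi_s(\mathbf x)=\exp(-|\mathbf x-\mathbf y|/\sqrt s)$. We claim that there are $\Lambda$ and $s_0$ such that
\begin{equation}\label{onestep}
\E\,\phi_s(\mathbf X_{(\Lambda-1)s})\le\Lambda^{-dm/2+\delta}\phi_{\Lambda s}(\mathbf X_0)\qquad\text{for }s\ge s_0 .
\end{equation}
For Brownian motion this holds with the factor $C\Lambda^{-dm/2}$, for every $\Lambda\ge4$. Fix $\Lambda$ with $\Lambda^\delta\ge2C$. Since $\phi_s\le\phi_{\Lambda s}^2$, Lemma \ref{BM}(a) bounds the left-hand side by $C'\phi_{\Lambda s}(\mathbf X_0)^2$. This gives \eqref{onestep} when $|\mathbf X_0-\mathbf y|/\sqrt s$ is large. When that ratio is bounded, Lemma \ref{BM}(b) gives it. For $t\le\Lambda s_0$ the lemma follows from Lemma \ref{BM}(a), and \eqref{onestep} carries it from $s$ to $\Lambda s$.
\end{proof}

\subsection{Loss of memory of an exchange}

\begin{lemma}\label{TV}
Given $m$ and $\alpha\in(0,1)$, if $\epsilon_1$ is small then, for all bounded measurable $f$,
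\[
|\mathbf P_tf(z^{x,y})-\mathbf P_tf(z)|\le C\|f\|\,\big(|x-y|/\sqrt t\big)^\alpha .
\]
\end{lemma}

\begin{proof}
Let $f_t=\mathbf P_tf$ and $|f|_\alpha=\sup_{z,x\ne y}|f(z^{x,y})-f(z)|/|x-y|^\alpha$. We find $\Lambda$ such that, for $r=|x-y|$ and $t\ge\Lambda r^2$,
\begin{equation}\label{absorb}
|f_t(z^{x,y})-f_t(z)|\le\tfrac14r^\alpha\sup_{t-\Lambda r^2\le s\le t}|f_s|_\alpha .
\end{equation}
The lemma follows by absorption, as in \cite{Si}. Indeed, use \eqref{absorb} when $t\ge2\Lambda r^2$ and the bound $2\|f\|$ otherwise. The finite number $S=\sup_{t\le T}t^{\alpha/2}|f_t|_\alpha$ then satisfies $S\le S/2+C\|f\|$. To prove \eqref{absorb}, normalize the supremum in it to be $1$ and fix a small $\theta>0$.

\emph{Step 1: a Brownian construction.} For a signed measure of mass zero, let $\|\cdot\|_{-\alpha}$ be the norm dual to the $\alpha$-H\"older seminorm. Let $B^+,B^-,B^1,\dots,B^M$ be independent Brownian motions started in a ball of radius $3$. At time $1$, give weight $1/n$ to each of the $n$ points $B^i_1$ nearest to $B^+_1$, and weight $-1/n$ to each of the $n$ nearest to $B^-_1$. Let $\omega_i$ be the total weight of $B^i$. We can choose $\Lambda,n,M$ so that
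\begin{equation}\label{cloud}
\E\Big\|\delta_{B_1^+}-\delta_{B_1^-}-\sum_i\omega_i\delta_{B^i_1}\Big\|_{-\alpha}+\E\Big\|\sum_i\omega_i\delta_{B^i_\Lambda}\Big\|_{-\alpha}\le\theta .
\end{equation}
Indeed the first term vanishes as $M\to\infty$. As $M\to\infty$ and then $n\to\infty$, the second tends to the expected distance between two Gaussian laws with covariance $2(\Lambda-1)D_p$ and centres $B_1^\pm$. That distance is $O(\Lambda^{(\alpha-1)/2})$.

\emph{Step 2: large $r$.} In both $z$ and $z^{x,y}$, move the tags not at $x,y$ by exchanges of length at most $\theta r$. We can arrange that they and $x,y$ have mutual distances at least $\theta'r$, where $\theta'=\theta'(\theta,m,M)>0$. This costs $2m(\theta r)^\alpha$. Choose $2M+2$ more sites within distance $r$ of $x$, with the same separation. At least $M+1$ of them have the same class, particle or hole, which we call the background. Using one of these as a buffer, write the exchange of $x$ and $y$ as three exchanges. Each moves an object of some class from a site $x^+$ to a background site $x^-$. It suffices to bound the effect of one such move by $2\theta r^\alpha$.

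Put tags on $x^+$, $x^-$ and the other $M$ background sites, keep the other tags, and run this larger chain until its first collision time $\tau$. Call the new tags $Z^i$, with $i\in\{+,-,1,\dots,M\}$. Let $z^i_s$ be the state in which $Z^i_s$ has the class of the object and the other new tags are background. By (P2), $Y^i_s=f_{t-s}(z^i_s)$ stopped at $\tau$ is a martingale. The states $z^i_s$ and $z^{l}_s$ differ by one exchange, so $|Y^i_s-Y^{l}_s|\le|Z^i_s-Z^{l}_s|^\alpha$. Compute the weights $\omega_i$ from the positions at time $r^2\wedge\tau$. Then
\[
Y_0^+-Y_0^-=\E\Big[\Big(Y^+-Y^--\sum_i\omega_iY^i\Big)_{r^2\wedge\tau}\Big]+\E\Big[\sum_i\omega_iY^i_{\Lambda r^2\wedge\tau}\Big].
\]
Each random variable on the right is bounded by the $\|\cdot\|_{-\alpha}$ norm of the corresponding combination of the $\delta_{Z^i}$. By Lemma \ref{BM} and \eqref{cloud}, the sum is at most $2\theta r^\alpha$ in absolute value when $r\ge r_*$ and $\epsilon_1$ is small.

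\emph{Step 3: bounded $r$.} An exchange with $r<r_*$ is a product of at most $2dr_*$ nearest neighbour exchanges. We may enlarge $\Lambda$ in \eqref{absorb}. So it suffices to make the left-hand side arbitrarily small for neighbours $x,y$.

We first show that, for a large fixed integer $t_0$ and small $\epsilon$, the laws at time $t_0$ of the chains started from $z$ and $z^{x,y}$ are within $Ct_0^{-1/2}\log t_0$ in total variation. We use entropy, as in \cite{BDKY}. Realize the stirring in (P1) by Poisson arrows. Let $Q$ be a cube of side $t_0$, and condition on the set $\mathcal G$ of arrows not contained in $Q$. Let $\mu_s$ be the conditional law of the stirring permutation from time $s$ to $t_0$. It has at most $V!$ atoms, where $V$ is $|Q|$ plus the number of arrows crossing the boundary of $Q$. For a bond $e$, let $\mu_s^e$ be the law of this permutation preceded by the exchange across $e$. The arrows of $\mathcal G$ do not change the entropy of $\mu_s$. Differentiating the entropy in $s$ gives
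\[
\sum_{e\subset Q}(1-C\epsilon)p(e)\int_0^{t_0}\E\,\mathrm{KL}(\mu_s^e\,|\,\mu_s)\,ds\le\E[V\log V]\le C|Q|\log t_0 ,
\]
where $\mathrm{KL}$ is relative entropy. By Pinsker's inequality, $\E\|\mu^e_s-\mu_s\|_{TV}\le Ct_0^{-1/2}\log t_0$ for some $s$ and some translate $e$ of $\{x,y\}$. Translate space and time so that $e=\{x,y\}$ and the process starts at time $s$.

The stirring trajectories that visit $Q$ stay in a finite $\mathcal G$-measurable set. With probability tending to one as $\epsilon\to0$, none of the other clocks in (P1) rings within interaction range of that set. On this event the final state is the same function, for both initial states, of $\mathcal G$, those clocks and the stirred initial state. This proves the bound after time $t_0-s$, and hence after time $t_0$.

Now tag $x$ and $y$ if they are untagged, by extending the chain at its ends. The two initial states have the same $\xi^0$. Couple the two states at time $t_0$ maximally, conditionally on $\xi^0_{t_0}$. They agree except with probability $Ct_0^{-1/2}\log t_0$. Otherwise they differ by a bounded number of exchanges, of length at most a constant times one plus the largest displacement of a tag. By H\"older's inequality and Lemma \ref{BM}(a), $|f_t(z^{x,y})-f_t(z)|\le Ct_0^{(\alpha-1)/4}$, which is as small as we wish.
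\end{proof}

\subsection{Derivatives of the semigroup}
Fix an integer $K\ge2$. For $0\le m\le K$ and $1\le m\le K$ respectively, define
\[
\|F\|_m=\sum_{|A|=m}\|\dd_AF\|,\qquad \|F\|'_m=\sum_{|A|=m-1}\ \sum_{\substack{x,y\notin A\\|x-y|\le8KR}}\|\nabla_{x,y}\dd_AF\| .
\]

\begin{proposition}\label{tame}
Given $K$ and $\delta>0$, the following hold if $\epsilon_1$ is small.

(a) Let $q_t(x)=C\bar t^{\,-d/2+\delta}e^{-|x|/\sqrt{\bar t}}$. For $|x-x'|\le8KR$ and any constant $c$,
\[
\|\dd_xP_tF\|\le\sum_yq_t(x-y)\|\dd_yF\|,\qquad
\|\nabla_{x,x'}P_tF\|\le\bar t^{\,-1/2}\sum_yq_t(x-y)\|\dd_yF-c\| .
\]

(b) Let $L\ge1$ and $\|F\|_m\le BL^m$ for $1\le m\le K$. Then for these $m$ and $t\le L^2$,
\[
\|P_tF\|_m+\bar t^{\,1/2}\|P_tF\|'_m\le CBL^{m+\delta}.
\]
\end{proposition}

\begin{proof}
Let $\delta'>0$ be small. Start two chains with $m$ tags from $z$ and $z^{x,x'}$. By Lemma \ref{TV}, the difference of their laws at time $t/2$ has total mass at most $C\bar t^{\,-\alpha/2}$, with $\alpha$ close to $1$. By H\"older's inequality and Lemma \ref{BM}(a), its mass with the weight $\exp(|\mathbf X_{t/2}-\mathbf X_0|/\sqrt{\bar t})$ is at most $C\bar t^{\,-1/2+\delta'/2}$. Apply Lemma \ref{heat} over the remaining time. The absolute difference of the laws at time $t$ then gives to $\{\mathbf X=\mathbf y\}$ a mass at most
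\begin{equation}\label{gradker}
C\,\bar t^{\,-1/2-dm/2+\delta'}\exp\big(-|\mathbf X_0-\mathbf y|/\sqrt{\bar t}\,\big).
\end{equation}
When it is nonzero, $\nabla_{x,x'}F$ equals $\pm(\dd_xF-\dd_{x'}F)$ evaluated with $x$ and $x'$ empty. So (a) follows from \eqref{rep}, Lemma \ref{heat} and \eqref{gradker} with $m=1$.

For (b), let $f_t(z)=\dd_AP_tF(\xi^0)$, where $A$ is the set of the $m$ tags. We compare $\partial_tf_t=\dd_A\cL P_tF$ with $\mathbf Lf_t$. Jumps far from all tags contribute equally to both. So do jumps near an isolated tag, by the definition of the coupling. Consider a cluster $A'$ with $|A'|\ge2$. Its contribution to either expression is a bounded combination of differences of $\dd_{A\setminus A'}P_tF$. Each difference is between configurations that have the same number of particles and differ only within distance $2R$ of $A'$. Such configurations are joined by a bounded number of exchanges in that region. Therefore
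\[
\sum_{\mathbf x}\ \sup_{z:\,\mathbf X=\mathbf x}|(\partial_t-\mathbf L)f_t(z)|\le C\sum_{l<m}\|P_tF\|'_l=:S_t .
\]
Duhamel's formula, Lemma \ref{heat} and \eqref{gradker} give
\begin{align*}
\|P_tF\|_m&\le C\bar t^{\,\delta'}\Big(\|F\|_m+\int_0^tS_s\,ds\Big),\\
\|P_tF\|'_m&\le C\bar t^{\,\delta'}\Big(\bar t^{\,-1/2}\|F\|_m+\int_0^t(t-s)^{-1/2}S_s\,ds\Big).
\end{align*}
Induction on $m$ proves (b) with the loss $L^{2m\delta'}$. Take $\delta'\le\delta/(2K)$.
\end{proof}

\section{Flat configurations}\label{flat}

We fix, in this order,
\[
\beta=\frac1{200d},\qquad \kappa\ll\beta,\qquad\sigma\ll\kappa,\qquad K=\lceil20d/\sigma\rceil,\qquad\delta\ll\sigma/K .
\]
These numbers depend only on $d$, as do the constants in exponents of the form $O(\cdot)$. Then we fix $\epsilon_1$ as required in Section \ref{second}, then a large $L_0$, and finally $\epsilon_0$. Length scales $L$ are large and satisfy $L^2\le T$. A quantity is \emph{negligible} if it is $O(L^{-n})$ for every $n$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. All estimates are uniform in the density $\rho\in[0,1]$.

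For $f:\Z^d\to\R$ define
\[
[f]_L=\sup_Q\frac{|\sum_{x\in Q}f(x)|}{r^{d-1}(1+\dist(0,Q)/L)},\qquad \cF_L=\{\eta:[\eta-\rho]_L\le L^\sigma\},
\]
where $Q$ runs over the cubes of side $r\le L$. The configurations in $\cF_L$ are called \emph{flat}. If $|f|\le1$, cubes at distance more than $L^2$ contribute at most $1$, so only polynomially many cubes matter. Since $r^{d/2}\le r^{d-1}$, we have $[\eta-\rho]_L\le L^\delta$ w.o.p.\ under $\nu_\rho$.

\subsection{Propagation of flatness}

\begin{lemma}\label{match}
(a) Let $1\le h\le L$ and let $\omega\ge0$ satisfy $\omega(x)\le C\omega(y)$ for $|x-y|\le dh$. Suppose that $\|\dd_xF\|\le\omega(x)$, and that $\|\nabla_{x,y}F\|\le\omega(x)/h$ for neighbours $x,y$. Then
\[
|F(\eta)-F(\zeta)|\le C[\eta-\zeta]_L\frac{\log 2h}{h}\sum_x(1+|x|/L)\,\omega(x).
\]
In particular, for any $F$ and $1\le t\le L^2$,
\begin{equation}\label{contr}
|P_tF(\eta)-P_tF(\zeta)|\le C[\eta-\zeta]_L\,t^{-1/2+2\delta}\sum_x(1+|x|/L)\|\dd_xF\| .
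\end{equation}
(b) For every $\eta$ and $1\le t\le L^2$,
\begin{align}
|\nabla u(t,x)|&\le Ct^{-1/2+2\delta},\label{ugrad}\\
|u(t,x)-\rho|&\le C\big([\eta-\rho]_L+L^\delta\big)\,t^{-1/2+2\delta}(1+|x|/L).\label{uflat}
\end{align}
(c) For $t\le L^2$ and any cube $Q$, w.o.p.\ $|\sum_{x\in Q}(\eta_t(x)-u(t,x))|\le L^{3\delta}|Q|^{1/2}$.
\end{lemma}

\begin{proof}
Match sites where $\eta>\zeta$ with sites where $\eta<\zeta$ inside dyadic cubes of side $2,4,\dots\le h$, forming as many pairs as possible at each stage. In a cube $Q$ of side $r$, at most $C[\eta-\zeta]_Lr^{d-1}(1+\dist(0,Q)/L)$ new pairs are formed. Exchanging one pair changes $F$ by at most $Crh^{-1}\inf_Q\omega$. The same count bounds the unmatched sites in a cube of the last stage, and we flip these. Summing over cubes and stages proves the first claim. Proposition \ref{tame}(a) with $h=\sqrt t$ then gives \eqref{contr}.

Apply \eqref{contr} to $F=\eta(x)$. If $\zeta$ is a unit translate of $\eta$ then $[\eta-\zeta]_L\le1$; with translation invariance this gives \eqref{ugrad}. Averaging $\zeta$ over $\nu_\rho$ gives \eqref{uflat}, because $\nu_\rho P_t$ has density $\rho$.

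The bracket of the martingale $s\mapsto P_{t-s}F(\eta_s)$ is at most
\begin{equation}\label{bracket}
C\int_0^t\sum_{|x-y|\le R}\|\nabla_{x,y}P_sF\|^2\,ds .
\end{equation}
For $F=\sum_{x\in Q}\eta(x)$ this is at most $CL^{4\delta}|Q|$, by Proposition \ref{tame}(a) and Young's inequality. The jumps are at most $1$, by \eqref{rep}. Bernstein's inequality for martingales gives (c).
\end{proof}

\subsection{Interpolation}
Define
\[
\langle F\rangle_L=\max_{0\le m\le K}L^{-m}\|F\|_m+\sup_xe^{|x|/L}\|\dd_xF\|,
\]
and call $F$ \emph{$L$-tame} if $\langle F\rangle_L\le L^{3d}$. This norm decreases in $L$. By the Leibniz rule, Proposition \ref{tame}(b), \eqref{rep} and Lemma \ref{BM}(a),
\begin{equation}\label{alg}
\langle FF'\rangle_L\le C\langle F\rangle_L\langle F'\rangle_L,\qquad\langle P_tF\rangle_L\le CL^\delta\langle F\rangle_L\quad(t\le L^2).
\end{equation}
Put $\gamma=L^{-1-\sigma}$ and introduce the Taylor polynomial
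\[
\cT F(\eta;v)=\sum_{|A|<K}\dd_AF(\eta)\prod_{x\in A}v(x).
\]
Suppose that $\langle F\rangle_L\le L^{4d}$, $\|v\|\le\gamma$ and $0\le\eta+v\le1$. Taylor's formula along the segment from $\eta$ to $\eta+v$ gives
\begin{equation}\label{taylor}
|\nu_{\eta+v}(F)-\cT F(\eta;v)|\le\gamma^K\|F\|_K\le L^{-10}.
\end{equation}
Moreover a sample $\eta'$ of $\nu_{\eta+v}$ satisfies $[\eta'-\eta]_L\le L^\delta$ w.o.p.

\begin{lemma}\label{interp}
Let $\langle F\rangle_L\le L^{4d}$, $\theta\ge L^{-4}$ and $\Lambda\ge L^\delta$. Suppose that $|F|\le\theta$ on $\{[\eta-\rho]_L\le2\Lambda\}$. If $[\eta-\rho]_L\le\Lambda$, then $|\cT F(\eta;v)|\le C\theta$ for all real $v$ with $\|v\|\le2\gamma$. In particular $\sum_x|\dd_xF(\eta)|\le C\theta/\gamma$.
\end{lemma}

\begin{proof}
Let $v_0=\frac\gamma2(1-2\eta)$. By \eqref{taylor}, the polynomial $s\mapsto\cT F(\eta;v_0+s(v-v_0))$ is bounded by $2\theta$ for $|s|\le1/5$. Its degree is less than $K$, so it is bounded by $C\theta$ at $s=1$. For the same reason each homogeneous part of $\cT F(\eta;\cdot)$ is bounded by $C\theta$. The linear part gives the last claim.
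\end{proof}

\begin{lemma}\label{reg}
Let $F$ be $L$-tame with $|F|\le\theta$ on $\cF_L$, where $\theta\ge L^{-4}$. Let $F^*=P_sF$ with $L^2/3\le s\le L^2$. If $[\eta-\rho]_L\le L^{\sigma/2}$, then for all $x,y$,
\[
|F^*(\eta)|\le2\theta,\qquad|\dd_xF^*(\eta)|\le\theta L^{1-d+O(\sigma)},\qquad|\nabla_{x,y}F^*(\eta)|\le\theta|x-y|L^{-d+O(\sigma)} .
\]
\end{lemma}

\begin{proof}
For $0\le i\le K$ let $F_i=P_{is/K}F$, $\Lambda_i=L^{\sigma(1-i/(4K))}$ and $\Omega_i=\{[\eta-\rho]_L\le\Lambda_i\}$. Start from a configuration in $\Omega_{i+1}$, possibly changed at two sites. By Lemma \ref{match}(b,c), after time $s/K$ it satisfies $[\eta-\rho]_L\le\Lambda_i/4$ w.o.p. Hence $|F_i|\le2\theta$ on $\Omega_i$. Let $M_i$ be the supremum of $|\dd_xF_i(\eta)|$ over all $x$ and all $\eta$ with $[\eta-\rho]_L\le\Lambda_i/4$. By \eqref{rep} and Lemma \ref{TV}, up to a negligible term,
\begin{equation}\label{locgrad}
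|\nabla_{x,y}F_{i+1}|\le|x-y|\,L^{-1+O(\delta)}M_i\qquad\text{on }\Omega_{i+1}.
\end{equation}
To bound $\dd_xF_{i+1}(\eta)$ we may set $\eta(x)$ equal to the majority value in the ball of radius $L^{1-\sigma}$ around $x$. If $\eta(y)=\eta(x)$, then $\dd_xF_{i+1}(\eta)-\dd_yF_{i+1}(\eta)$ equals $\pm\nabla_{x,y}F_{i+1}$ at $\eta$ flipped at $x$. Average over such $y$ in the ball, and use Lemma \ref{interp} and \eqref{locgrad}:
\[
M_{i+1}\le C\theta\gamma^{-1}L^{-d(1-\sigma)}+L^{-\sigma/2}M_i .
\]
Since $M_0\le L^{3d}$ and $K\sigma\ge20d$, both $M_{K-1}$ and $M_K$ are at most $\theta L^{1-d+O(\sigma)}$. A last use of \eqref{locgrad} concludes the proof.
\end{proof}

\section{Renormalization}\label{RG}

\begin{proposition}\label{main}
For every $\rho$ and $\sqrt{L_0}\le L\le\sqrt T$ the following hold.

(a) There is an odd kernel $k_L$, supported in $\{|x|\le L\}$, such that
\[
\sum_x|x|\,|k_L(x)-k_p(x)|\le L_0^{-1/8}-L^{-1/4}
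\]
and $V_L=P_{L^2}(j-k_L\cdot\eta)$ satisfies $|V_L|\le L^{-5/2}$ on $\cF_L$.

(b) There is an odd $L$-tame function $W_L$ with $\bb W_L=b_{L^2}$ and $|W_L|\le L^{-15/4}$ on $\cF_L$.
\end{proposition}

Note that $V_L$ is odd, and $L$-tame by \eqref{alg}. For $L\le L_0$ we take $k_L=k_p$ and $W_L=V_L=P_{L^2}w$, which works when $\epsilon_0$ is small. Any larger scale can be written as
\[
L'=\lambda L,\qquad\lambda=L^\kappa .
\]
We prove the proposition at $L'$, assuming it at $L$ and at $\ell=L^{9/10}$. In this section $A\lesssim B$ means $A\le L^{O(\kappa)}B$.

\subsection{Coupling of two flat configurations}
Let $s_1=L^{2-2\beta}$. Let $Q$ be a cube centred at $0$ whose side $r_0$ is within $2$ of $L^{1-2\beta}$, and let $U=\{x\in\Z^d:|x|\le L^{1+\sigma}\}$. Let $g_t$ be the heat kernel on $\R^d$ of $\mathcal A=\sum_{i,l}\cD[k_\ell]_{il}\partial_i\partial_l$. For an initial configuration $\eta$ with mean profile $u$, define
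\[
v_\eta(t,x)=\sum_yg_{t-s_1}(x-y)\,\big(u(s_1,y)-\rho\big).
\]

\begin{lemma}\label{couple}
Let $\eta,\zeta\in\cF_{L'}$ and $L'^2/2\le t\le L'^2$. Then
\begin{equation}\label{v}
|\nabla^nv_\eta(t,x)|\le L^{O(\sigma)}L'^{-1-n}\qquad(n\le2,\ |x|\le L').
\end{equation}
There is a coupling of $\eta_t$ and $\zeta_t$ such that, for all $x\in U$,
\begin{align}
\E|\eta_t(x)-\zeta_t(x)|&\lesssim L^{-1+\beta},\label{few}\\
\E\big|\Av_{x+Q}(\eta_t-\zeta_t)-(v_\eta-v_\zeta)(t,x)\big|&\lesssim L^{-1-\beta}.\label{sub}
\end{align}
\end{lemma}

In $d=2$ the error in \eqref{sub} is smaller than the fluctuations of either process.

\begin{proof}
Up to a constant, $\nabla^nv_\eta(t,x)$ is $P_{s_1}(\phi\cdot\eta)$ with $\phi=\nabla^ng_{t-s_1}(x-\cdot)$, and its mean under $\nu_\rho$ is zero. Use Proposition \ref{tame}(a) with $c$ equal to the value of $\phi$ at the exchanged site. It shows that Lemma \ref{match}(a) applies with $h=L'$ and $\omega(y)=L^{O(\delta)}L'^{-d-n}e^{-|y|/L'}$. This proves \eqref{v}.

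\emph{The coupling.} Let $B_i$ be the ball of radius $iL^{1+2\kappa}$ around $0$. By \eqref{contr} and Kantorovich duality, we can couple $\eta_{s_1}$ and $\zeta_{s_1}$ so that the number $\mathsf n$ of their discrepancies in $B_4$ satisfies
\[
\E\,\mathsf n\lesssim L^{d-1+\beta}.
\]
Replace $\zeta_{s_1}$ by $\eta_{s_1}$ outside $B_4$. By \eqref{rep} and Lemma \ref{BM}(a), this changes the law of $\zeta_s$ in $B_3$ negligibly, for each $s\le t$. The functions evaluated below depend negligibly on the sites outside $B_3$, so we ignore this replacement. Join $\eta_{s_1}$ to $\zeta_{s_1}$ by a chain with $\mathsf n$ links and let it evolve. There are never more than $\mathsf n$ discrepancies, and Lemma \ref{heat} with $m=1$ gives \eqref{few}.

\emph{The linear equation.} Let $\phi$ be the normalized indicator of $x+Q$, mollified on the scale $r_1=L^{1-4\beta}$. The bound \eqref{few} holds at every site. So replacing $\Av_{x+Q}$ by $\phi$ costs $\lesssim L^{-1+\beta}r_1/r_0\lesssim L^{-1-\beta}$. Put $\phi_s=g_{t-s}*\phi$ and $F_s=P_{\ell^2}(\phi_s\cdot\eta)$. We have $\|\nabla^n\phi_s\|\le Cr_1^{-d-n}$ and $\sum_y|\nabla\phi_s(y)|\le C/r_1$. The trapezoidal rule for $\phi_s(y')-\phi_s(y)$, and Taylor's formula on the support of $k_\ell$, give
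\[
(\partial_s+\cL)F_s=\sum_y\nabla\phi_s(y)\cdot\tau_yV_\ell+P_{\ell^2}\mathcal E_s,\qquad\sup_y\|\dd_y\mathcal E_s\|\le C\ell\,r_1^{-d-3}.
\]
Apply Dynkin's formula on $[s_1,t]$ to $F_s(\eta_s)-F_s(\zeta_s)$. Then $\phi\cdot(\eta_t-\zeta_t)-\phi_{s_1}\cdot(\eta_{s_1}-\zeta_{s_1})$ is a sum of four terms, which we bound in $L^1$.

(i) At the two endpoints we replace $F_s$ by $\phi_s\cdot\eta$. By \eqref{rep} this costs $C\ell r_1^{-d-1}\E\,\mathsf n$.

(ii) By Lemma \ref{match}(b,c), $\tau_{-y}\eta_s$ and $\tau_{-y}\zeta_s$ lie in $\cF_\ell$ w.o.p., for $s\ge s_1$ and $y\in B_2$. Outside $B_2$, $\nabla\phi_s$ is negligible. So the terms with $V_\ell$ contribute $\lesssim L^2\ell^{-5/2}/r_1$.

(iii) By \eqref{rep}, the terms with $\mathcal E_s$ contribute $\lesssim L^2\ell r_1^{-d-3}\E\,\mathsf n$.

(iv) For the martingale we use two bounds, in which $|y-y'|\le R$:
\begin{equation}\label{two}
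\|\nabla_{y,y'}F_s\|\lesssim r_1^{-d-1},\qquad\sup_z\sum_{y,y'\ne z}\|\dd_z\nabla_{y,y'}F_s\|\lesssim\ell\,r_1^{-d-1}.
\end{equation}
The first is Proposition \ref{tame}(a). For the second, conservation of particles gives
\[
\nabla_{y,y'}F_s=\sum_{x'}\big(\phi_s(x')-\phi_s(y)\big)\,\nabla_{y,y'}P_{\ell^2}[\eta(x')].
\]
Terms with $|x'-y|>\lambda\ell$ are negligible. By translation invariance, the others contribute at most $C\lambda\ell r_1^{-d-1}\|P_{\ell^2}[\eta(0)]\|_2'$. This last norm is at most $C\ell^\delta$, by Proposition \ref{tame}(b) at scale $\ell$ with $B=1/\ell$.

The jumps of $\eta_s$ or $\zeta_s$ that are not common to the whole chain have total rate at most $C\mathsf n$. A common jump changes the martingale by $\nabla_{y,y'}F_s(\eta_s)-\nabla_{y,y'}F_s(\zeta_s)$. In the square of this difference, bound one factor by the first estimate in \eqref{two} and sum the other using the second. The bracket therefore grows at rate $\lesssim\mathsf n\ell r_1^{-2d-2}$, and the martingale contributes $\lesssim(L^2\ell r_1^{-2d-2}\E\,\mathsf n)^{1/2}$.

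Up to $O(\kappa)$, the exponents of $L$ in (i)--(iv) are
\[
-\tfrac{11}{10}+(4d+5)\beta,\qquad-\tfrac54+4\beta,\qquad-\tfrac{11}{10}+(4d+13)\beta,\qquad-\tfrac d2-\tfrac1{20}+(4d+\tfrac92)\beta .
\]
All four are less than $-1-\beta$.

Finally, by \eqref{bracket} and the gradient bound used for \eqref{v}, the variances of $\phi_{s_1}\cdot\eta_{s_1}$ and $\phi_{s_1}\cdot\zeta_{s_1}$ are $\lesssim s_1L^{-d-2}\le L^{-2-2\beta}$. The difference of their means is $\int\phi\,(v_\eta-v_\zeta)(t,\cdot)$. By \eqref{v}, it differs from $(v_\eta-v_\zeta)(t,x)$ by $\lesssim r_0L^{-2}$.
\end{proof}

\subsection{Expansion of an odd observable}
Let $t=L'^2-2L^2$, and write $v_\eta$ for the restriction of $v_\eta(t,\cdot)$ to $U$. A function $\Psi$ on $\R^U$ is odd if $\Psi(\check v)=-\Psi(v)$.

\begin{lemma}\label{step}
Let $F$ be odd and $L$-tame, with $|F|\le\theta$ on $\cF_L$ and $\theta\ge L^{-4}$. There are an odd linear form $\Psi_1$ and an odd quadratic form $\Psi_2$ on $\R^U$, with $|\Psi_i(v)|\le C\theta(\|v\|/\gamma)^i$, such that on $\cF_{L'}$
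\begin{align*}
|P_{L'^2-L^2}F(\eta)-\Psi_1(v_\eta)|&\le\theta\lambda^{-3}L^{O(\sigma)},\\
|P_{L'^2-L^2}F(\eta)-\Psi_1(v_\eta)-\Psi_2(v_\eta)|&\le\theta\lambda^{-4}L^{O(\sigma)} .
\end{align*}
\end{lemma}

\begin{proof}
Let $F^*=P_{L^2}F$ and fix one $\zeta\in\cF_{L'}$. Given $\eta\in\cF_{L'}$, use the coupling of Lemma \ref{couple}. Let $\psi=v_\eta-v_\zeta$ on $U$ and $\psi=0$ elsewhere. By \eqref{v}, $\|\psi\|\le\gamma/4$. For $\vartheta\in[\gamma/4,\gamma/2]$, sample $\eta'$ and $\zeta'$ independently from the product measures with densities
\[
\eta_t+\vartheta(1-2\eta_t)\qquad\text{and}\qquad\zeta_t+\vartheta(1-2\zeta_t)+\psi .
\]
By Lemma \ref{match}(b,c), all four configurations satisfy $[\,\cdot-\rho]_L\le L^{\sigma/4}$ w.o.p. Tile $\Z^d$ by translates of $Q$. For a tile $Q'\subset U$, \eqref{v}--\eqref{sub} give
\begin{equation}\label{tiles}
\E\Av_{Q'}|\eta'-\zeta'|\lesssim L^{-1+\beta},\qquad\E|\Av_{Q'}(\eta'-\zeta')|\lesssim L^{-1-\beta}.
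\end{equation}
Here we used that the sampling noise in a tile is $O((\gamma/r_0^d)^{1/2})$, which is smaller than $L^{-1-\beta}$.

Transform $\zeta'$ into $\eta'$ as follows. In each tile $Q'\subset U$, match as many opposite discrepancies as possible and exchange each pair. Flip all other discrepancies. Perform these operations at independent uniform times in $[0,1]$. At any fixed time, the number of particles in a cube is a sum of independent bounded terms, with mean between its values for $\zeta'$ and $\eta'$. So the intermediate configuration satisfies $[\,\cdot-\rho]_L\le L^{\sigma/2}$ w.o.p., and Lemma \ref{reg} bounds the expected effect of each operation. Flips outside the tiles contained in $U$ have negligible total effect, by \eqref{alg}. With \eqref{tiles} we get
\[
|\E F^*(\eta')-\E F^*(\zeta')|\lesssim L^d\big(L^{-1+\beta}\,\theta r_0L^{-d}+L^{-1-\beta}\,\theta L^{1-d}\big)\lesssim\theta L^{-\beta}.
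\]
By \eqref{taylor}, the difference on the left is within $2L^{-10}$ of a polynomial in $\vartheta$ of degree less than $K$. The bound thus extends, up to a constant, to the value of that polynomial at $\vartheta=0$:
\begin{equation}\label{Psi}
|P_tF^*(\eta)-\Psi(v_\eta)|\lesssim\theta L^{-\beta},\qquad\Psi(v)=\E\,\cT F^*\big(\zeta_t;(v-v_\zeta)1_U\big).
\end{equation}

The polynomial $\Psi$ does not depend on $\eta$. By Lemma \ref{interp} it is bounded by $C\theta$ for $\|v\|\le\gamma$. The function $P_tF^*$ is odd, the set $\cF_{L'}$ is symmetric, and $v_{\check\eta}=\check v_\eta$. So \eqref{Psi} remains true if we replace $\Psi$ by its odd part, and we do so. Its homogeneous parts $\Psi_i$ come from symmetric $i$-linear forms of norm at most $C\theta\gamma^{-i}$. Being odd, they vanish on constant functions. Hence $\Psi_0=0$ and, by \eqref{v},
\[
|\Psi_i(v_\eta)|\le C\theta\,\frac{\|v_\eta-v_\eta(0)\|}{\gamma}\Big(\frac{\|v_\eta\|}{\gamma}\Big)^{i-1}\le C\theta\,\frac{L^{O(\sigma)}}{\lambda^2}\Big(\frac{L^{O(\sigma)}}{\lambda}\Big)^{i-1}.
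\]
Sum over $i\ge2$ or over $i\ge3$, and recall that $\kappa\ll\beta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
(a) Apply Lemma \ref{step} to the components of $V_L$, with $\theta=L^{-5/2}$. Take expectations in \eqref{sub} at time $L'^2$, and average $\zeta$ over $\nu_\rho$. Use also \eqref{v} to bound $\partial_tv_\eta=\mathcal Av_\eta$ between $t$ and $L'^2$. For $\eta\in\cF_{L'}$ and $x\in U$ this gives
\[
\big|v_\eta(x)+\rho-\Av_{x+Q}u(L'^2,\cdot)\big|\le\lambda^{-3}L^{-1+O(\sigma)} .
\]
Define $k_{L'}$ by $(k_{L'}-k_L)\cdot\eta=\Psi_1\big((\Av_{x+Q}\eta)_{x\in U}\big)$. Since $\Psi_1$ vanishes on constants,
\[
|V_{L'}|\le L^{-5/2}\lambda^{-3}L^{O(\sigma)}\le L'^{-5/2}\qquad\text{on }\cF_{L'} .
\]
The kernel $k_{L'}-k_L$ is odd and supported within distance $2L^{1+\sigma}\le L'$. Its first absolute moment is at most $CL^{-1/2+2\sigma}\le L^{-1/4}-L'^{-1/4}$.

(b) Apply Lemma \ref{step} to $W_L$, with $\theta=L^{-15/4}$, and define for all $\eta$
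\[
W_{L'}(\eta)=P_{L'^2-L^2}W_L(\eta)-\Psi_1(v_\eta)-\Psi_2(v_\eta).
\]
This function is odd, and on $\cF_{L'}$ it is at most $L^{-15/4}\lambda^{-4}L^{O(\sigma)}\le L'^{-15/4}$. As functions of $\eta$, the $v_\eta(x)$ with $x\in U$ have norm $\langle\cdot\rangle_{L'}$ at most $CL'^\delta$. The coefficients of $\Psi_1$ and $\Psi_2$ have absolute sum at most $C\theta\gamma^{-2}|U|^2\le L^{2d}$. By \eqref{alg}, $W_{L'}$ is $L'$-tame.

It remains to check that $\bb$ annihilates the two subtracted terms. The functions $v_\eta(x)$ are translates of one another. Since $\{-x,-y\}$ is a translate of $\{x,y\}$,
\[
\bb[v_\eta(x)]=\bb[v_\eta(-x)],\qquad\bb[v_\eta(x)v_\eta(y)]=\bb[v_\eta(-x)v_\eta(-y)] .
\]
The coefficients of $\Psi_1$ and $\Psi_2$ change sign under reflection, so $\bb[\Psi_i(v_\eta)]=0$. By \eqref{bcomm}, $\bb W_{L'}=b_{L'^2}$.
\end{proof}

\subsection{Closing the bootstrap}

\begin{proposition}\label{close}
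If $\epsilon_0$ is small enough, \eqref{H} holds for every $T$.
\end{proposition}

\begin{proof}
Assume \eqref{H} with $T\ge T_0$, where $T_0$ is large. Let $L=T^{49/200}$ and $t=T-2L^2$. By \eqref{bcomm}, $b_{2L^2}=\bb F^*$ with $F^*=P_{L^2}W_L$. We have
\[
\bb F^*(\eta)=\sum_x(\dd_xF^*)(\tau_x\eta),\qquad[\tau_x\eta-\rho]_L\le(1+|x|/L)[\eta-\rho]_L .
\]
Terms with $|x|>L^{1+\sigma/4}$ are negligible. Lemma \ref{reg} therefore gives, for every $\rho$,
\[
|b_{2L^2}(\eta)|\le L^{-11/4+O(\sigma)}\qquad\text{if }[\eta-\rho]_L\le L^{\sigma/8}.
\]
Now start from an arbitrary configuration. Since $L^2=T^{49/100}$, \eqref{ugrad} and Lemma \ref{match}(c) show that w.o.p.\ $[\tau_{-x}\eta_t-u(t,x)]_L\le L^{\sigma/8}$ for all $|x|\le T$. Also $|X_t|\le T$ w.o.p. By \eqref{bcomm},
\[
|b_T(\eta)|=\big|\E\,b_{2L^2}(\tau_{-X_t}\eta_t)\big|\le L^{-11/4+O(\sigma)}\le T^{-5/8}.
\]
Choose $T_0$ so that $T^{-5/8}\le\epsilon_1(1+2T)^{-3/5}$ for $T\ge T_0$. As $\|b_s\|$ is nonincreasing, \eqref{H} implies $(\mathrm H_{2T})$. The number $T_0$ does not depend on $\epsilon$, and $\|b_s\|\le C\epsilon$. So $(\mathrm H_{T_0})$ holds when $\epsilon_0$ is small.
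\end{proof}

\section{Proof of the theorems}\label{proofs}

All the preceding estimates now hold for all times.

\subsection{Proof of Theorem \ref{thF}}
The function $x\mapsto\nu_\rho(\dd_xP_t[\eta(y)])$ is a probability distribution, symmetric about $y$. Hence $\Gamma_\rho(P_t(k\cdot\eta))=\cD[k]$. For $4L^2/3\le t\le2L^2$, Lemma \ref{reg} and \eqref{alg} give
\[
|\cD_t(\rho)-\cD[k_L]|=|\Gamma_\rho(P_{t-L^2}V_L)|\le L^{-1/2+O(\sigma)} .
\]
So $\cD_t$ converges, and
\begin{equation}\label{rate}
|\cD_t(\rho)-\cD(\rho)|\le Ct^{-1/5},\qquad|\cD[k_L]-\cD(\rho)|\le CL^{-2/5},\qquad|\cD(\rho)-D_p|\le L_0^{-1/8}.
\end{equation}
In particular the symmetric part of $\cD$ is positive definite. By \eqref{alg}, $\|\dd_x\dd_yP_tj\|\le Ct^\delta e^{-\max(|x|,|y|)/\sqrt t}$ for $t\ge1$. So $\cD_t$ is Lipschitz in $\rho$ with constant $Ct^{d+1}$. Optimizing in $t$ shows that $\cD$ is H\"older with exponent $1/(5d+6)$.

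We prove \eqref{microfick} for large $t$. Let $L=t^{9/40}$, fix $x_0\in Q$, and put $\rho=u(t-L^2,x_0)$. By \eqref{ugrad} and Lemma \ref{match}(c),
\begin{equation}\label{isflat}
\tau_{-x}\eta_{t-L^2}\in\cF_L\quad\text{w.o.p., for all }x\in Q .
\end{equation}
Proposition \ref{main}(a) gives, for $x\in Q$,
\begin{equation}\label{pointfick}
\E_\eta[\tau_xj(\eta_t)]=\sum_yk_L(y)\big(u(t,x+y)-u(t,x)\big)+O(t^{-9/16}).
\end{equation}
Shifting $Q$ by at most $L$ changes a fraction $O(t^{-1/40})$ of its sites. By \eqref{ugrad}, the average of \eqref{pointfick} over $Q$ is therefore
\[
-\cD[k_L]\Av_Q\nabla u+O(t^{-1/2-1/40+2\delta}).
\]
By \eqref{isflat} and \eqref{uflat}, $|u(t,x)-\rho|\le L^{-1+O(\sigma)}$ on $Q$. With \eqref{rate} and the H\"older continuity of $\cD$, this proves \eqref{microfick}.

Lemma \ref{step} is now available at all scales. We can thus repeat the induction for Proposition \ref{main}(a) with $(\epsilon_0/\epsilon)w$ in place of $j$ and with zero initial kernel. As in \eqref{rate}, this gives $|\cD_t-\cD|\le C\epsilon t^{-1/5}$. Under pure stirring, $x\mapsto\nu_\rho(\dd_xP_tw)$ evolves by a symmetric random walk, so $\Gamma_\rho(P_tw)$ is constant. By (P1), $\cD_t-\cD_0=\Gamma_\rho(P_tw)-\Gamma_\rho(w)=o(\epsilon)$ for each fixed $t$. Letting $t\to\infty$ proves the last claim. \qed

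\subsection{Proof of Theorem \ref{thH}}
By conditioning and passing to subsequences, we may assume that the initial configurations are deterministic. Fix a time horizon $t_*$, and put $u^N(t,y)=u(tN^2,\lfloor Ny\rfloor)$.

\emph{The mean current.} By the trapezoidal rule, $\cJ^N_t(G)$ equals
\begin{equation}\label{comp}
\int_0^{tN^2}F(\eta_s)\,ds,\qquad F=N^{-d-1}\sum_xG(x/N)\cdot\tau_xj,
\end{equation}
up to $O(tN^{-1}\|G\|_{C^2})$ and a martingale of variance $O(tN^{-d})$. By \eqref{pointfick} and \eqref{ugrad}, both terms in \eqref{microfick} at time $s$ are pointwise $O(s^{-1/2+2\delta})$. We may therefore replace $G$ at time $s$ by its averages over cubes of side $\lceil s^{1/4}\rceil$, at a total cost $O(N^{-1/3}\|G\|_{C^1})$. By H\"older continuity we may also replace $\cD_{il}(u)\nabla_lu$ by $\nabla_lH_{il}(u)$ in \eqref{microfick}. Summing by parts, we get for $t\le t_*$
\begin{equation}\label{mean}
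\E\,\cJ^N_t(G)=\int_0^t\!\!\int\sum_{i,l}H_{il}(u^N)\,\partial_lG_i+O\big(N^{-a}\|G\|_{C^2}\big).
\end{equation}
This is uniform over initial configurations and over $G$ with support of bounded diameter.

\emph{Fluctuations.} Divide $[0,t]$ into intervals of equal length $\tau\approx N^{-a/2}$, and let $S=\tau N^2$. By Proposition \ref{tame}(a), the function $F$ in \eqref{comp} satisfies
\[
\sum_{|x-y|\le R}\Big\|\nabla_{x,y}\int_0^sP_rF\,dr\Big\|^2\le CS^{1+2\delta}N^{-d-2}\qquad(s\le S).
\]
So the increment of \eqref{comp} over one interval has conditional variance at most $C\tau^2N^{4\delta}$. The sum of the conditionally centred increments thus tends to zero in $L^2$.

Apply \eqref{mean} to each conditional mean. The total error is $O(N^{-a}/\tau)$. For the interval starting at microscopic time $s$, the profile $u(s+r,x)$ is replaced by $P_r[\eta(x)](\eta_s)$. This variable has mean $u(s+r,x)$. By \eqref{bracket} its variance is at most $C\int_r^\infty q^{-1-d/2+2\delta}\,dq\le Cr^{-1/2}$. Since $H$ is Lipschitz, we conclude that $\cJ^N_t(G)-\E\,\cJ^N_t(G)\to0$ in probability.

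\emph{The equation.} Let $g^p_t$ be the heat kernel associated with $D_p$. For a matrix field $f$ define
\[
\mathcal Kf(t)=\int_0^t\sum_{i,l}\partial_i\partial_lg^p_{t-s}*f_{il}(s)\,ds,\qquad
\|f\|_*=\sum_{y\in\Z^d}\frac{\|e^{-t}f\|_{L^2([0,t_*]\times(y+[0,1)^d))}}{(1+|y|)^{d+1}} .
\]
The operator $\mathcal K$ is bounded for $\|\cdot\|_*$, with a norm depending only on $d$ and $D_p$. For nearby cubes this follows from Plancherel's theorem. For distant cubes it follows from the exponential decay of $\int_0^\infty e^{-t}|\nabla^2g_t^p(x)|\,dt$. Extend $H$ to $\R$ with slope $D_p$ outside $[0,1]$. By \eqref{rate} with $L_0$ large, the map
\[
z\mapsto g^p_t*\rho_0+\mathcal K\big(H(z)-D_pz\big)
\]
is a contraction. Let $\rho$ be its fixed point. Every weak solution is a fixed point, so there is at most one.

Let $\varphi_N$ be a mollifier on the scale $N^{-a/(d+4)}$, and define
\[
z^N(t,y)=\pi_0^N\big(\varphi_N(y-\cdot)\big)+\int_0^t\sum_{i,l}\partial_i\partial_l\varphi_N*H_{il}(u^N(s,\cdot))(y)\,ds .
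\]
By \eqref{mean}, $z^N(t,y)-\E\,\pi_t^N(\varphi_N(y-\cdot))\to0$ uniformly. By \eqref{ugrad} and $4\delta<a/(d+4)$, it follows that $z^N-u^N$ is bounded and tends to zero for each $t>0$. The same holds for $e^N=\varphi_N*H(u^N)-H(z^N)$. Duhamel's formula reads
\[
z^N=g_t^p*z^N(0,\cdot)+\mathcal K\big(H(z^N)-D_pz^N+e^N\big).
\]
Since $g_t^p*z^N(0,\cdot)\to g_t^p*\rho_0$ boundedly, the contraction property gives $\|u^N-\rho\|_*\to0$. So $\rho$ takes values in $[0,1]$, and its weakly continuous version is a weak solution. The limit of $\cJ^N_t(G)$ now follows from \eqref{mean}. Taking $G=\nabla f$ gives the limit of $\pi^N_t(f)$. \qed

\subsection{Proof of Theorem \ref{thE}}
Let $t/2\le s\le t$ and $L=\sqrt t$. Starting from $\nu_\rho$, Lemma \ref{match}(b,c) gives $\E[\eta_s-\rho]_L\le L^{O(\delta)}$. By \eqref{contr},
\[
|\nu_\rho P_{s+t}F-\nu_\rho P_tF|\le C_F\,t^{-1/2+O(\delta)} .
\]
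So $\nu_\rho P_t$ converges at this rate to a measure $\mu_\rho$. It is invariant by the Feller property, and it is translation invariant with density $\rho$. By \eqref{bcomm}, $\partial_\rho\nu_\rho P_tF=\nu_\rho(\bb P_tF)$ is bounded by $\|F\|_1$. Hence $\rho\mapsto\mu_\rho(F)$ is Lipschitz.

For an arbitrary $\eta$ take $L=t^{9/40}$ and $\rho=u(t-L^2,x)$. By \eqref{isflat} and \eqref{contr},
\[
\E_\eta[\tau_xF(\eta_t)]=\nu_\rho P_{L^2}F+O(L^{-1+O(\sigma)})=\mu_\rho(F)+O(t^{-1/5}).
\]
The case $F=\eta(0)$ shows that $|u(t,x)-\rho|\le Ct^{-1/5}$, so we may replace $\rho$ by $u(t,x)$.

Finally, if $\mu$ is invariant then $\mu(F)=\int\mu_{u(t,0)}(F)\,\mu(d\eta)+O(t^{-1/5})$. Any limit point of the law of $u(t,0)$ under $\mu$ represents $\mu$ as a mixture of the $\mu_\rho$. \qed

\end{document}
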